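\documentclass[reqno]{amsart}
\usepackage[a4paper,margin=22mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cn}{\cdot\nabla}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Os}{O_{\mathrm s}}
\newcommand{\Om}{O_{\mathrm m}}
\newcommand{\Op}{O_{\mathrm p}}
\newcommand{\err}{\mathfrak e}
\newcommand{\be}{\mathbf e}
\newcommand{\bff}{\mathbf f}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\title{The Anisotropic Onsager Conjecture for Ideal Magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

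\begin{document}

\begin{abstract}
Caflisch, Klapper and Steele gave conditions on the H\"older exponents $\gamma_v$ of the velocity and $\gamma_B$ of the magnetic field under which weak solutions of ideal MHD conserve the total energy or the cross-helicity. We prove that both conditions are sharp in the whole square $0<\gamma_v,\gamma_B<1$, the critical lines excepted. If $\min\{2\gamma_v+\gamma_B,\gamma_v+2\gamma_B\}<1$, the two quantities can be prescribed simultaneously, with nonzero magnetic helicity. If $\gamma_B<1/3$, the cross-helicity can vary although the velocity is smooth. We also obtain steady Euler flows of class $C^\gamma$, for every $\gamma<1/3$, on which a smooth force does positive work. The results extend the recent theorem of Giardi and Sz\'ekelyhidi. The proof is a convex integration scheme in which the material and the magnetic derivative play interchangeable roles.
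\end{abstract}
\maketitle

\section{Introduction}

This paper concerns distributional solutions, on $\T^3=(\R/2\pi\mathbb Z)^3$, of the equations of ideal incompressible magnetohydrodynamics,
\begin{equation}\tag{MHD}\label{mhd}
 \begin{cases}
 \partial_tv+\ddiv(v\otimes v-B\otimes B)+\nabla p=0,\\
 \partial_tB+\curl(B\times v)=0,\\
 \ddiv v=\ddiv B=0.
 \end{cases}
\end{equation}
Our conventions are $(Du)^{jk}=\partial_ku^j$ and $(\ddiv S)^j=\partial_kS^{jk}$, and $\av f$ is the average of $f$ over $\T^3$. Smooth solutions conserve the total energy and the cross-helicity,
\[
 \mathcal E(t)=\av{|v|^2+|B|^2},\qquad \mathcal H(t)=\av{v\cdot B},
\]
and, if $\av B=0$, the magnetic helicity $\av{B\cdot\curl^{-1}B}$. We determine for which H\"older exponents the first two conservation laws can fail.

\begin{theorem}[Main Theorem]\label{main}
Let $0<\gamma_v,\gamma_B<1$ satisfy
\begin{equation}\label{range}
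 \min\{2\gamma_v+\gamma_B,\ \gamma_v+2\gamma_B\}<1 .
\end{equation}
Let $e,h\in C^\infty(\R)$ be bounded together with each of their derivatives, with $\inf e>2\sup|h|$. Then \eqref{mhd} has a weak solution with
\[
 v\in C^{\gamma_v}(\T^3\times\R),\qquad B\in C^{\gamma_B}(\T^3\times\R),\qquad
 \mathcal E=e,\qquad \mathcal H=h .
\]
The field $B$ is bounded away from zero, has zero mean, and has constant nonzero magnetic helicity. Along every integral curve of $B(t,\cdot)$, the fields $v$ and $B$ are H\"older continuous with the respective exponents $\min\{1,\gamma_v/(1-\gamma_B)\}$ and $\min\{1,\gamma_B/(1-\gamma_B)\}$, uniformly in $t$ and in the curve.
\end{theorem}

In particular the energy may be strictly decreasing, and either field may be almost Lipschitz if the other is rough enough. Outside \eqref{range} the cross-helicity can still vary.

\begin{theorem}[Smooth velocity]\label{smooth}
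For every $0<\gamma_B<1/3$ there is a weak solution of \eqref{mhd} on $\T^3\times[-1,1]$ with $v\in C^\infty$ and $B\in C^{\gamma_B}$ nowhere zero, whose cross-helicity is strictly increasing.
\end{theorem}

This is deduced from a construction for the steady Euler equations.

\begin{theorem}[Steady flows]\label{steady}
There is a divergence-free $f\in C^\infty(\T^3;\R^3)$ such that, for every $0<\gamma<1/3$, the system $\ddiv(u\otimes u)+\nabla p=f$, $\ddiv u=0$ has a weak solution $u\in C^\gamma(\T^3)$ with $\av{f\cdot u}>0$.
\end{theorem}

For $\gamma>1/3$ the commutator estimate of \cite{CET} forces $\av{f\cdot u}=0$.

\subsection{Context}
For the Euler equations, Onsager's conjecture says that $1/3$ is the threshold for conservation of energy. Rigidity above $1/3$ is due to Constantin, E and Titi \cite{CET}. Following the work of De Lellis and Sz\'ekelyhidi \cite{DS}, Isett \cite{Is} constructed, for every $\gamma<1/3$, a nonzero solution in $C_tC^\gamma_x$ with compact support in time. Energy profiles were prescribed in \cite{BDSV}, and the planar case was settled in \cite{GR}.

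For \eqref{mhd} the threshold is a curve in the plane of the two exponents. Its rigid side is due to Caflisch, Klapper and Steele \cite{CKS}; see also \cite{KL}. Our theorems supply the flexible side.

\begin{corollary}\label{cor}
Let $0<\gamma_v,\gamma_B<1$, and consider the weak solutions of \eqref{mhd} on $\T^3\times[0,1]$ with $v\in C_tC_x^{\gamma_v}$ and $B\in C_tC_x^{\gamma_B}$.
\begin{enumerate}
\item[(i)] All of them conserve $\mathcal E$ if $\min\{3\gamma_v,\gamma_v+2\gamma_B\}>1$. Some do not if this minimum is less than $1$.
\item[(ii)] All of them conserve $\mathcal H$ if $\min\{3\gamma_B,2\gamma_v+\gamma_B\}>1$. Some do not if this minimum is less than $1$.
\end{enumerate}
\end{corollary}
\begin{proof}
The conservation statements are those of \cite{CKS,KL}. If $3\gamma_v<1$, take Isett's solution and $B=0$. If $3\gamma_B<1$, use Theorem~\ref{smooth}. In the two remaining cases \eqref{range} holds.
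\end{proof}

We do not treat the critical lines, which contain the endpoint problem for the Euler equations. Also, the necessary condition on the profiles is $e(t)\ge2|h(t)|$ for each $t$. Our stronger uniform condition is used only for the initial iterate.

\subsection{Overview of the mathematical literature}
Nonconservative solutions without symmetry were first found in the energy class \cite{BBV} and in $L^\infty$ \cite{FLS}. Miao, Nie and Ye \cite{MNY} reached every exponent below $1/3$ for $2\frac12$-dimensional solutions, whose magnetic helicity vanishes. Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP2} obtained nonzero magnetic helicity with exponent $1/200$, by perturbing with volume-preserving diffeomorphisms. They had introduced this device in \cite{EPP1} to construct steady Euler flows with a small H\"older exponent.

The closest work is that of Giardi and Sz\'ekelyhidi \cite{GS1,GS2}. In \cite{GS2} they construct solutions with nonzero magnetic helicity and nonconstant $\mathcal E$ and $\mathcal H$, together with the estimates along field lines, for
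\[
 \gamma_v<\tfrac13,\qquad \gamma_B<\tfrac12,\qquad 2\gamma_v+\gamma_B<1 .
\]
Theorem~\ref{main} contains their theorem, removes the first two restrictions, adds the region $\gamma_v+2\gamma_B<1$, and prescribes both invariants. We know of no earlier nonconservative solution with $\gamma_v>1/3$.

Several ingredients of our proof come from \cite{GS1,GS2}: the use of flows of divergence-free displacement fields, the charts that straighten the material and magnetic derivatives, the approximate antiderivative \eqref{F}, the composition of a corrector flow with a principal flow, and the second-order expansion of the latter. The idea of making the stress disjointly supported by a linear correction is that of Giri and Radu \cite{GR}, with antecedents in the temporal correctors of \cite{BV,CL}. We use none of the estimates of these papers.

\subsection{Organization of the paper}
Section~\ref{s:over} is an informal outline. The iterative proposition is stated in Section~\ref{s:scheme} and proved in Sections~\ref{s:charts}--\ref{s:close}. The theorems are deduced in Section~\ref{s:limit}. Three technical lemmas are proved in the appendices.

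\section{Overview of the Proof}\label{s:over}

The induction equation says that $V=\partial_t+v\cn$ commutes with $B\cn$. The momentum equation says that $(V^2-(B\cn)^2)x$ is a gradient. Neither statement changes when the two operators are exchanged. We therefore call them $X$ and $Y$, where $X$ belongs to the rougher field, and we let that field cancel the stress. The choice $X=V$ gives the range $2\gamma_v+\gamma_B<1$, and the choice $X=B\cn$ gives $\gamma_v+2\gamma_B<1$. Three new devices make it possible to treat both choices at once.

\emph{Local oscillations.} In \cite{GR,GS2}, different waves are separated by profiles that oscillate in time, and the corrector solves a Cauchy problem. Along magnetic field lines there is neither a global clock nor a Cauchy problem. We give each wave its own local phase and use quasi-periodic profiles of the neighbouring phases. The phases also oscillate in space, slightly faster than the background. The corrector is then given by a finite, local, algebraic recursion.

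\emph{Gevrey bounds.} We propagate bounds on all derivatives along $\nabla$, $X$ and $Y$, with constants $n!^2$. The frequencies grow so fast that all losses are absorbed. No mollification of the fields is needed, so the induction equation is never disturbed.

\emph{Tilted waves.} Each wave comes in two copies, whose profiles are tilted in opposite senses along $Y$. Shifting amplitude from one copy to the other changes the cross-helicity and leaves the stress unchanged.

The exponents arise as follows. Let $\beta<\gamma$ be the exponents attached to $X$ and $Y$, and let $\varepsilon$ be the ratio of two consecutive frequencies. In one step the stress must shrink by a factor of about $\varepsilon^{2\beta}$. The quadratic errors have relative size $\varepsilon^{2\gamma}$, and the transport error has relative size $\varepsilon^{1-\gamma}$. Thus the scheme closes when $\beta<\gamma<1-2\beta$.

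\section{Inductive Scheme}\label{s:scheme}

\subsection{Pairs and derivative classes}
A \emph{pair} consists of smooth divergence-free fields $v,B$ on $\T^3\times\R$ that solve the induction equation. We put $V=\partial_t+v\cn$ and identify $B$ with $B\cn$, so that $[V,B]=0$. Throughout an iteration, $(X,Y)$ is either $(V,B)$ or $(B,V)$. The symbols $Z,Z'$ range over $\{X,Y\}$, and $u_Z\in\{v,B\}$ is the spatial part of $Z$. Set
\[
 \mathcal M=Xu_X-Yu_Y .
\]
We write $\equiv$ for equality up to a spatial gradient. The momentum equation is then $\mathcal M\equiv0$.

An \emph{alphabet} $\mathscr A$ is a finite family of vector fields, called \emph{letters}. A \emph{word} is a composition of letters. For a function with scalar, vector or matrix values we write $f=O_{\mathscr A}(\kappa)$ if
\begin{equation}\label{class}
 |\mathsf Ef|\le C^{n+1}n!^2\,\kappa\qquad\text{for every word $\mathsf E$ of length $n\ge0$.}
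\end{equation}
Constants $C$ may depend on the fixed parameters, but never on the frequency $\lambda$, the pair, the point or the summation indices. A function $\Psi$ is \emph{Gevrey} if $|\partial^\alpha\Psi|\le C^{|\alpha|+1}|\alpha|!^2$. All fixed cutoff functions are chosen Gevrey. An alphabet is \emph{closed} if the bracket of any two letters is a combination of letters with $O(1)$ coefficients. The next lemma is proved in Appendix~\ref{a:class}.

\begin{lemma}\label{calc}
For a fixed alphabet $\{E_i\}$ the following hold. Parts (i)--(iii) hold pointwise.
\begin{enumerate}
\item[(i)] $O(\kappa)O(\kappa')=O(\kappa\kappa')$, and each letter maps $O(\kappa)$ to $O(\kappa)$.
\item[(ii)] Let $f=O(\kappa)$. Let $D_1,\dots,D_n$ have the form $\sum c_iE_i+c_0$, with scalars $c_i$ and a matrix $c_0$ that are uniformly $O(1)$. Then $|D_1\cdots D_nf|\le C^{n+1}n!^2\kappa$. In particular, estimates persist when the letters are replaced by $O(1)$ combinations of them.
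\item[(iii)] If $\Psi$ is Gevrey near the values of $f$ and $E_if=O(1)$ for all $i$, then $\Psi(f)=O(1)$.
\item[(iv)] Suppose that the alphabet is closed, that $\xi$ is an $O(1)$ combination of letters, and that $c_0=O(1)$. If $(\partial_\tau+\xi)f_\tau=c_0f_\tau$ and $f_0=O(\kappa)$, then $f_\tau=O(\kappa)$ for $|\tau|\le1$. The hypotheses are needed only along the trajectory in question.
\end{enumerate}
\end{lemma}

Given a pair and \emph{rates} $\mathrm r=(r_0,r_X,r_Y)$, we write $O_{\mathrm r}$ for the class with letters $r_0^{-1}\partial_j$, $r_X^{-1}X$, $r_Y^{-1}Y$. Estimates persist when the rates are increased. This alphabet is closed if $Du_Z=O_{\mathrm r}(r_Z)$ for both $Z$. Since $\partial_t\av f=\av{Vf}$,
\begin{equation}\label{avg}
 f=O_{\mathrm r}(\kappa)\quad\Longrightarrow\quad\av f=O_{\mathrm r}(\kappa).
\end{equation}
For functions of time alone, the class does not depend on the pair.

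\subsection{Inductive assumptions and iterative proposition}
Fix $0<\beta<\gamma<1-2\beta$, and put $\beta_X=\beta$, $\beta_Y=\gamma$. Fix $b>1$ so close to $1$ that
\begin{equation}\label{b}
 b-1\le\min\{\beta,\gamma-\beta\},\qquad b(\beta+\gamma)<\min\{2\gamma,1\},\qquad 2b\beta<1-\gamma .
\end{equation}
For a frequency $\lambda$ and a small $\sigma>0$ set
\[
 \lambda_+=\lambda^b,\qquad L=\lambda^\sigma,\qquad \omega_Z=\lambda^{1-\beta_Z},\qquad d_Z=\lambda_+^{-\beta_Z}.
\]
The \emph{slow rates} are $\mathrm s=(\lambda,\omega_X,\omega_Y)$. We write $f\preceq\kappa$ if \eqref{class} holds for these rates with $C=1$. A subscript $+$ means that $\lambda$ is replaced by $\lambda_+$, and $\preceq_+$ refers to the new pair.

\begin{proposition}[The iterative step]\label{step}
Let $M\ge1$. For every sufficiently small $\sigma>0$ there are $C,\lambda_*$ such that the following holds for $\lambda\ge\lambda_*$. Suppose that a pair, a symmetric matrix field $R$, and functions $P(t),Q(t)$ satisfy
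\begin{gather}
 M^{-1}\le|B|\le M,\qquad Du_Z\preceq\omega_Z,\qquad R\preceq d_X^2/L,\label{H1}\\
 P-d_X^2\preceq d_X^2/L,\qquad Q\preceq d_Xd_Y/L.\label{H2}
\end{gather}
Then there are a new pair, obtained by two pushforwards under flows of divergence-free fields, and a symmetric field $R^+$, such that
\begin{gather}
 \mathcal M^+-\mathcal M\equiv\ddiv(R^+-R),\label{C1}\\
 \av{u_Z^+-u_Z}=0,\qquad u_Z^+-u_Z\preceq_+Cd_Z,\label{C2}\\
 Du_Z^+\preceq_+\omega_{Z,+},\qquad R^+\preceq_+d_{X,+}^2/L_+,\label{C3}\\
 \mathcal E^+-\mathcal E-P\preceq_+d_{X,+}^2/(2L_+),\qquad
 \mathcal H^+-\mathcal H-Q\preceq_+d_{X,+}d_{Y,+}/(2L_+).\label{C4}
\end{gather}
\emph{Steady case.} Assume \eqref{H1}. Suppose also that $X=B$, $v=0$, that $B$ and $R$ are independent of $t$, and that $R$ is supported in $\{|x_3|\le\ell\}$ with $\ell\le2$. Then \eqref{C1}--\eqref{C3} can be achieved with $v^+=0$, with $B^+$ and $R^+$ independent of $t$, and with $B^+-B$ and $R^+$ supported in $\{|x_3|\le\ell+2/L\}$.
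\end{proposition}

\subsection{Parameters and notation}
Put
\[
 \varepsilon=\lambda/\lambda_+,\qquad \Xi=\lambda^{1-\gamma}\lambda_+^\gamma,\qquad \Omega_Z=\Xi d_Z .
\]
The principal displacement will have size $1/\Xi$. From the definitions and \eqref{b},
\begin{equation}\label{scales}
 \frac\lambda\Xi=\varepsilon^\gamma,\qquad \frac\Xi{\lambda_+}=\varepsilon^{1-\gamma},\qquad
 \Omega_Y=\omega_Y,\qquad \Omega_X=\varepsilon^{\beta-\gamma}\omega_X\le\lambda,\qquad d_Y\le\varepsilon d_X .
\end{equation}
Section~\ref{s:charts} produces an integer $K$ that depends only on $M$. The symbol $L^*$ denotes a power of $L$ whose exponent depends only on $K$ and may change from line to line. Likewise
\[
 \err=L^*(\varepsilon^{2\gamma}+\varepsilon).
\]
We shall use finitely many inequalities of the form $L^*\varepsilon^a\le1$, with $a>0$ depending only on $\beta,\gamma,b$. We choose $\sigma$ so small that they all hold. Next we fix an integer $N\ge1$ with $L^{-N}\le\varepsilon$, and finally we take $\lambda$ large. With $\mu=L^{2K+1}\lambda$ and $\Lambda=\lambda_+/L^2$, the other rates that we need are
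\[
 \mathrm m=(\mu,L\Omega_X,L\Omega_Y),\qquad \mathrm p=(\Lambda,L\Omega_X,L\Omega_Y),\qquad
 \mathrm f=(\Lambda,\Lambda d_X,\Lambda d_Y).
\]
Componentwise, $\mathrm s\le\mathrm m\le\mathrm p\le\mathrm f=L^{-2}\mathrm s_+$.

\section{Charts and Amplitudes}\label{s:charts}

We now assume the hypotheses of Proposition~\ref{step}. In the steady case the variable $t$ is omitted from all constructions, and we take $P=d_X^2$.

\subsection{Charts and partition}
We write $\omega_V,\omega_B$ for the slow rates attached to $V,B$. The following quantitative form of the Frobenius theorem is proved in Appendix~\ref{a:chart}.

\begin{lemma}\label{chart}
There is $c_0=c_0(M)>0$ with the following property. Let $z_0=(t_0,x_0)$, and let $\bff_1,\bff_2,\bff_3$ be an orthonormal frame with $\bff_3=B(z_0)/|B(z_0)|$. Then
\[
 y\longmapsto\exp(y^0V+y^3B)\,(t_0,\,x_0+y^1\bff_1+y^2\bff_2)
\]
defines coordinates on the box $|\hat y|_\infty<c_0$, where $\hat y=(\omega_Vy^0,\lambda y^1,\lambda y^2,\omega_By^3)$. In these coordinates $V=\partial_{y^0}$ and $B=\partial_{y^3}$. The matrix with rows $\nabla y^1,\nabla y^2,\nabla y^3$ is $\Os(1)$, and it is within $C(M)|\hat y|$ of the matrix with rows $\bff_1,\bff_2,\bff_3/|B(z_0)|$.
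\end{lemma}

Let $s^X,s^Y$ be $y^0,y^3$, ordered so that $Zs^Z=1$. Define the distance between two points of spacetime as the infimum of $\int|c(\tau)|\,d\tau$ over the paths $\dot z=\sum c_i(\tau)E_i$ joining them, where the $E_i$ are the slow letters. In a chart, the letters and the fields $\partial_{\hat y^j}$ are bounded combinations of one another. Hence, on a ball of fixed radius about $z_0$, this distance is comparable to the Euclidean distance in $\hat y$, with constants depending only on $M$.

Choose a small $\rho_0=\rho_0(M)$ and a maximal $\rho_0$-separated set $\{z_J\}$, and let $y_J$ be the chart at $z_J$. Take a fixed bump function of $\hat y_J$ that equals $1$ on the ball of radius $\rho_0$ about $z_J$ and is supported in the ball of radius $C(M)\rho_0$. After normalization we obtain
\[
 \sum_J\chi_J^2=1,\qquad\chi_J=\Os(1).
\]
By comparison of volumes in a chart, each support meets a bounded number of others. For small $\rho_0$ we have $|\omega_Ys_J^Y|\le1/4$ on $\supp\chi_J$. Moreover, $y_{J'}$ is defined near $\supp\chi_J$ whenever the supports of $\chi_J$ and $\chi_{J'}$ meet.

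The waves are indexed by $I=(J,i,\varsigma)$, with $1\le i\le6$ and $\varsigma=\pm1$. Distinct indices $I,I'$ are \emph{neighbours} if $\supp\chi_J\cap\supp\chi_{J'}\ne\emptyset$. Assign colours $c(I)\in\{1,\dots,K\}$ so that each index and its neighbours have pairwise distinct colours. A greedy choice achieves this with $K=K(M)$.

\subsection{Directions and amplitudes}
Let $\bar\zeta_1,\dots,\bar\zeta_6$ be the vectors $(\be_j\pm\be_k)/\sqrt2$ with $j<k$. The matrices $\bar\zeta_i\otimes\bar\zeta_i$ form a basis of the symmetric matrices, and their sum is $2\Id$. For $I=(J,i,\varsigma)$, choose a unit vector $\mathbf k$ orthogonal to $\bar\zeta_i$ and to $B(z_J)$, independent of $\varsigma$. Let $\phi_I$ be the linear combination of $y_J^1,y_J^2$ with $\nabla\phi_I(z_J)=\mathbf k$. Let $\nu_I$ be the linear combination of $y_J^1,y_J^2,y_J^3$ with $\nabla\nu_I(z_J)=\bar\zeta_i\times\mathbf k$. Then
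\begin{equation}\label{frame}
 Z\phi_I=0,\qquad Z\nu_I=\text{const},\qquad
 \zeta_I:=\nabla\phi_I\times\nabla\nu_I=\Os(1),\qquad [Z,\zeta_I]=0,
\end{equation}
and $|\zeta_I-\bar\zeta_i|\le C(M)\rho_0$ on $\supp\chi_J$.

Put $\varrho=1$ in the general case. In the steady case let $\varrho(x_3)$ equal $1$ for $|x_3|\le\ell$ and vanish for $|x_3|\ge\ell+1/L$, with Gevrey bounds at scale $1/L$. In both cases $\varrho=\Os(1)$. The tensor that we wish to produce is
\[
 T=\varrho^2T_0,\qquad T_0=\tfrac13\bigl(P+\av{\tr R}\bigr)\Id-R=\tfrac13d_X^2\bigl(\Id+\Os(1/L)\bigr).
\]
It satisfies $\ddiv T\equiv-\ddiv R$, and $\av{\tr T}=P$ in the general case. If $\rho_0$ is small, then near $\supp\chi_J$ we have $T_0=\sum_i\alpha_{J,i}\,\zeta_I\otimes\zeta_I$, with $\alpha_{J,i}=\Os(d_X^2)$ and $\alpha_{J,i}\ge d_X^2/10$.

Let $\vartheta(t)=\Os(1)$ satisfy $|\vartheta|\le1/2$. This function is chosen in Subsection~\ref{ss:theta}, and $\vartheta=0$ in the steady case. Define
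\[
 a_I=\varrho\chi_J\bigl(\tfrac12(1+\varsigma\vartheta)\alpha_{J,i}\bigr)^{1/2}=\Os(d_X).
\]
Then
\begin{equation}\label{decomp}
 \sum_Ia_I^2\,\zeta_I\otimes\zeta_I=T,\qquad \sum_I\varsigma a_I^2\,\zeta_I\otimes\zeta_I=\vartheta T .
\end{equation}

\subsection{Phases and profiles}
Let $\mathbf n=(n_c)_{c=1}^K$ with $n_c=2^{(c-1)/K}$. For $k\in\mathbb Z^K\setminus\{0\}$, the number $k\cdot\mathbf n$ is a nonzero algebraic integer of degree at most $K$. Its conjugates are bounded by $2K|k|_\infty$. Hence
\begin{equation}\label{dio}
 |k\cdot\mathbf n|\ge(2K|k|_\infty)^{1-K}.
\end{equation}
An index $I$ of colour $c$ receives the phase
\[
 \theta_I=n_c\Omega_Xs_J^X+L^{2c}\lambda y_J^1 .
\]
The \emph{colours of $I$} are its own colour and those of its neighbours. For each such colour $c$, carried by the index $I'$, put on $\supp\chi_J$
\[
 \Theta_I^c=\theta_{I'}+\varsigma n_c\,\omega_Ys_J^Y .
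\]
The last term is the tilt, and it is omitted in the steady case. Functions of $\Theta_I$ will depend only on these entries. We have
\begin{equation}\label{dTheta}
 X\Theta_I^c=\Omega_Xn_c,\qquad Y\Theta_I^c=\varsigma\Omega_Yn_c,
\end{equation}
where $Y\Theta_I^c=0$ in the steady case.

Fix a nonzero $2\pi$-periodic Gevrey function $g$ supported in $[-1,1]$ modulo $2\pi$. On $\T^K$ define
\[
 G_I(\theta)=C_I\,g(\theta^{c(I)})\prod_{I'\text{ neighbour of }I}g(\theta^{c(I')}+\pi),\qquad
 H_I=\partial_{\mathbf n}^NG_I,\qquad \partial_{\mathbf n}=\mathbf n\cdot\nabla_\theta .
\]
By \eqref{dio}, $H_I\neq0$. We choose $C_I$ so that $H_I^2$ has mean one. Only finitely many different profiles occur. Define
\begin{equation}\label{F}
 F_I=\sum_{j=0}^{N-1}(-1)^j\Omega_X^{-j-1}(X^ja_I)\,(\partial_{\mathbf n}^{N-1-j}G_I)(\Theta_I).
\end{equation}
Under $X$ the sum telescopes. Since $\omega_X/\Omega_X\le1/L$, we obtain
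\begin{equation}\label{Fest}
 F_I=\Om(1/\Xi),\qquad ZF_I=\Om(d_Z),\qquad XF_I=a_IH_I(\Theta_I)+\Om(\varepsilon d_X).
\end{equation}

\emph{The supports of the $F_I$ are pairwise disjoint.} Indeed, suppose that a point lies in $\supp F_I\cap\supp F_{I'}$ with $I\neq I'$. Then $I$ and $I'$ are neighbours. The tilts are at most $1/2$. So $G_I$ forces $\theta_I\in[-\frac32,\frac32]$ modulo $2\pi$, whereas $G_{I'}$ forces $\theta_I\in\pi+[-\frac32,\frac32]$. This is impossible.

\subsection{Oscillatory terms}

\begin{lemma}\label{osc}
Let $\varphi$ be a real phase with $\nabla\varphi=O_{\mathrm r}(\rho)$ and $|\nabla\varphi|\ge\rho/C$. Let $S=O_{\mathrm r}(\kappa)$ have compact support in the domain of $\varphi$.
\begin{enumerate}
\item[(i)] If $S$ is scalar, then $\av{Se^{i\varphi}}=\av{S_1e^{i\varphi}}$ for some $S_1=O_{\mathrm r}(\kappa r_0/\rho)$.
\item[(ii)] If $S$ is a matrix and $S\nabla\varphi=0$, then $\ddiv(Se^{i\varphi})=\ddiv(S_1e^{i\varphi})$ for some $S_1=O_{\mathrm r}(\kappa r_0/\rho)$.
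\end{enumerate}
In both cases $\supp S_1\subset\supp S$.
\end{lemma}
\begin{proof}
For (i), take $S_1=i\ddiv(S\nabla\varphi/|\nabla\varphi|^2)$. For (ii), put
\[
 U^{jkl}=\frac{S^{jk}\partial_l\varphi-S^{jl}\partial_k\varphi}{i|\nabla\varphi|^2},\qquad S_1^{jk}=-\partial_lU^{jkl}.
\]
Then $(S-S_1)^{jk}e^{i\varphi}=\partial_l(U^{jkl}e^{i\varphi})$. The divergence of this vanishes, because $U$ is antisymmetric in $k,l$.
\end{proof}

Let $k\in\mathbb Z^K$ be supported on the colours of $I$, with $0<|k|_\infty\le L$, and put $\varphi=k\cdot\Theta_I$. Let $c$ be the largest colour with $k_c\ne0$, and set $\rho=|k_c|L^{2c}\lambda$. One term of $\nabla\varphi$ is $k_cL^{2c}\lambda\nabla y^1_{J'}$. The others are $\Os(\rho/L)$, since $\Omega_Z\le\lambda$. Therefore
\begin{equation}\label{grad}
 \nabla\varphi=\Os(\rho),\qquad|\nabla\varphi|\ge\rho/4,\qquad L^2\lambda\le\rho\le\mu .
\end{equation}
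By \eqref{dTheta}, \eqref{dio} and \eqref{scales}, $X\varphi$ and $Y\varphi$ are constants with
\begin{equation}\label{freq}
 |Z\varphi|\le2KL\Omega_Z,\qquad |X\varphi|\ge\Omega_X/L^*\ge L\omega_X,\qquad |Y\varphi|\le\omega_X .
\end{equation}
In particular $e^{i\varphi}=\Om(1)$. A \emph{mode of size $\kappa$} is a product $Se^{i\varphi}$, where $S=\Os(\kappa)$ is supported in $\supp(\varrho\chi_J)$. We record two facts.

(a) Let $\Psi$ be a fixed Gevrey function on $\T^K$ with zero mean, and let $S$ be as above. Then $S\Psi(\Theta_I)$ is a sum of at most $L^*$ modes of size $\kappa$ and a remainder $\Om(\varepsilon\kappa)$. Indeed, the Fourier coefficients of $\Psi$ are at most $C\exp(-|k|^{1/2}/C)$. Hence the part of $\Psi$ with $|k|_\infty>L$ is a Gevrey function multiplied by $\exp(-L^{1/2}/C)$, and this factor is at most $\varepsilon$.

(b) A sum over $I$ of at most $L^*$ modes of size $\kappa$ for each $I$ has spatial average $\Om(L^*\varepsilon\kappa)$. To see this, apply Lemma~\ref{osc}(i) $N$ times to each mode, and use the bounded overlap and \eqref{avg}.

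\subsection{Choice of $\vartheta$}\label{ss:theta}
Define the tensors
\[
 T_{ZZ'}=\sum_I(ZF_I)(Z'F_I)\,\zeta_I\otimes\zeta_I=\Om(d_Zd_{Z'}).
\]

\begin{lemma}\label{theta}
In the general case, $\vartheta$ can be chosen so that
\[
 \av{\tr T_{XX}}=P+\Om(\err d_X^2),\qquad \av{\tr T_{XY}}=Q+\Om(\err d_Xd_Y).
\]
\end{lemma}
\begin{proof}
The first identity holds for every admissible $\vartheta$, by \eqref{Fest}, \eqref{decomp}, (a) and (b).

For the second, note that $\Omega_Y/\Omega_X=d_Y/d_X$. Differentiating \eqref{F} gives
\[
 XF_I=a_IH_I+\dots,\qquad
 YF_I=\frac{d_Y}{d_X}\Bigl(\varsigma a_IH_I+(\omega_Y^{-1}Ya_I)\,\partial_{\mathbf n}^{N-1}G_I+\dots\Bigr).
\]
Each omitted term is the product of a profile, a slow word applied to $a_I$, and a positive power of $\omega_X/\Omega_X\le1/L$. In the product $(XF_I)(YF_I)$, replace every profile by its mean over $\T^K$. By (a) and (b), this changes $\av{\tr T_{XY}}$ by $\Om(\err d_Xd_Y)$. The function $H_I\,\partial_{\mathbf n}^{N-1}G_I$ is a derivative, so its mean is zero. Thus \eqref{decomp} gives
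\[
 \av{\tr T_{XY}}=\frac{d_Y}{d_X}\bigl(P\vartheta+L^{-1}\mathcal Q(\vartheta)\bigr)+\Om(\err d_Xd_Y).
\]
Here $\mathcal Q(\vartheta)$ is a finite combination, with bounded constant coefficients, of terms $\av{\sum_I(\mathsf Ea_I)(\mathsf E'a_I)|\zeta_I|^2}$. The words $\mathsf E,\mathsf E'$ are slow and have length at most $N+1$, and the coefficients may depend on $I$. By Lemma~\ref{calc} and \eqref{avg}, for admissible $\vartheta,\vartheta'$,
\[
 \mathcal Q(\vartheta)=\Os(d_X^2),\qquad
 \vartheta-\vartheta'=\Os(\kappa)\ \Longrightarrow\ \mathcal Q(\vartheta)-\mathcal Q(\vartheta')=\Os(\kappa d_X^2).
\]
We solve for $\vartheta$ by a finite iteration, in the manner of K\"all\'en \cite{Ka}. Put $\vartheta_0=0$ and
\[
 \vartheta_{j+1}=P^{-1}\bigl(Qd_X/d_Y-L^{-1}\mathcal Q(\vartheta_j)\bigr),\qquad 0\le j\le N.
\]
By \eqref{H2} and induction, $\vartheta_j=\Os(1/L)$ and $\vartheta_{j+1}-\vartheta_j=\Os(L^{-j-1})$. The choice $\vartheta=\vartheta_N$ proves the lemma.
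\end{proof}

\section{The Complete Deformation}\label{s:def}

\subsection{Deformations of a pair}
For an antisymmetric matrix field $W$, regarded as a contravariant tensor, put
\[
 \mathcal L_ZW=ZW-(Du_Z)W-W(Du_Z)^T,\qquad \mathcal N_ZW=ZW+(Du_Z)W-W(Du_Z)^T .
\]
The first operator is the Lie derivative.

\begin{lemma}\label{def}
Let $A$ be a smooth antisymmetric matrix field, and let $\Phi_\tau$ be the flow of $\xi=\ddiv A$ at fixed time. The pushforwards of $X,Y$ by the spacetime map $\Phi_1$ form a pair, with spatial parts $u_Z+w_Z$, where
\[
 w_Z=\ddiv W_Z,\qquad W_Z=\int_0^1\Phi_{\tau*}\mathcal L_ZA\,d\tau .
\]
The change of $\mathcal M$ is
\begin{equation}\label{force}
 \ddiv\bigl(\mathcal N_XW_X-\mathcal N_YW_Y+w_X\otimes w_X-w_Y\otimes w_Y\bigr).
\end{equation}
The change of $\av{u_Z\cdot u_{Z'}}$ is
\begin{equation}\label{inv}
 \av{w_Z\cdot w_{Z'}}-\av{Du_Z:W_{Z'}}-\av{Du_{Z'}:W_Z}.
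\end{equation}
\end{lemma}
\begin{proof}
The maps $\Phi_\tau$ preserve time and volume. They therefore preserve the commutation relation and the divergence constraints. We have $\partial_\tau\Phi_{\tau*}Z=\Phi_{\tau*}[Z,\xi]$. On antisymmetric tensors, $\ddiv$ commutes with $\mathcal L_Z$ and with $\Phi_{\tau*}$, because the volume form identifies it with the exterior derivative on one-forms. This gives the formula for $w_Z$.

The change of $Zu_Z$ is $Zw_Z+w_Z\cn u_Z+w_Z\cn w_Z$. Direct differentiation gives
\[
 Zw_Z=\ddiv\bigl(ZW_Z-W_Z(Du_Z)^T\bigr),\qquad w_Z\cn u_Z=\ddiv\bigl((Du_Z)W_Z\bigr).
\]
This proves \eqref{force}. Formula \eqref{inv} is an integration by parts.
\end{proof}

\subsection{Construction of the corrector}
Let $\mathcal N=\mathcal N_X\mathcal L_X-\mathcal N_Y\mathcal L_Y$. Then $\ddiv\mathcal NA$ is the part of \eqref{force} that is linear in $A$.

\begin{lemma}\label{wkb}
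For every matrix-valued mode $Se^{i\varphi}$ of size $d_X^2$, there is an antisymmetric mode $\tilde Ae^{i\varphi}$ of size $L^*\Xi^{-2}$ such that
\[
 \ddiv\bigl(Se^{i\varphi}+\mathcal N(\tilde Ae^{i\varphi})\bigr)\equiv\ddiv\Om(\varepsilon d_X^2).
\]
The remainder is supported in $\supp S$.
\end{lemma}
\begin{proof}
Consider first a mode of any size $\kappa$. Put $\varpi=X\varphi$, $\mathbf m=\nabla\varphi/|\nabla\varphi|$, and
\[
 A_0=S\mathbf m\otimes\mathbf m-\mathbf m\otimes S\mathbf m,\qquad S'=S-A_0-(\mathbf m\cdot S\mathbf m)\Id .
\]
Then $S'\mathbf m=0$. By Lemma~\ref{osc}(ii) and \eqref{grad}, $\ddiv((S-A_0)e^{i\varphi})$ equals, up to a gradient, the divergence of a mode of size $\kappa/L$. Both $\mathcal L_Z$ and $\mathcal N_Z$ are $Z$ plus a multiplication operator of size $\Os(\omega_Z)$. So \eqref{freq} gives
\[
 \mathcal N(\varpi^{-2}A_0e^{i\varphi})=\bigl(-A_0+\Os(\kappa/L)\bigr)e^{i\varphi}.
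\]
Adding $\mathcal N(\varpi^{-2}A_0e^{i\varphi})$ thus replaces the mode by one of size $\kappa/L$ with the same phase. Repeat this $N$ times, starting from $\kappa=d_X^2$. The potentials add up to a mode of size $d_X^2\varpi^{-2}\le L^*\Xi^{-2}$.
\end{proof}

By \eqref{Fest} and \eqref{decomp},
\[
 T_{XX}-T=\sum_Ia_I^2\bigl(H_I^2(\Theta_I)-1\bigr)\zeta_I\otimes\zeta_I+\Om(\varepsilon d_X^2).
\]
Expand the sum into modes by (a), apply Lemma~\ref{wkb} to each of them, add the potentials and take the real part. We obtain an antisymmetric field $A^{\rm c}=\Om(L^*\Xi^{-2})$ with
\begin{equation}\label{lin}
 \ddiv\mathcal NA^{\rm c}\equiv\ddiv\bigl(T-T_{XX}+\Om(\err d_X^2)\bigr).
\end{equation}
Apply Lemma~\ref{def} to $A^{\rm c}$. We mark the resulting flow, increments and pair by the superscript $\rm c$.

\subsection{Construction of the principal perturbation}
Compose $F_I,\phi_I,\nu_I$ with $(\Phi_1^{\rm c})^{-1}$. Mark the results by a tilde, and put $\tilde\zeta_I=\nabla\tilde\phi_I\times\nabla\tilde\nu_I=\Phi^{\rm c}_{1*}\zeta_I$. The identities in \eqref{frame} hold for these objects and the pair $(X^{\rm c},Y^{\rm c})$. The supports of the $\tilde F_I$ are still disjoint. Let $[\nabla\nu]$ be the antisymmetric matrix with entries $\epsilon^{jkl}\partial_l\nu$, so that $\ddiv(f[\nabla\nu])=\nabla f\times\nabla\nu$. Define
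\[
 f_I=\sqrt2\,\Lambda^{-1}\tilde F_I\sin(\Lambda\tilde\phi_I),\qquad A^{\rm p}=\sum_If_I[\nabla\tilde\nu_I].
\]
The new pair $(X^+,Y^+)$ is the deformation of $(X^{\rm c},Y^{\rm c})$ by $A^{\rm p}$. We mark the flow and the increments of this second deformation by the superscript $\rm p$.

\section{Estimates: Fields, Stresses and Invariants}\label{s:est}

\subsection{Corrector bounds}
By \eqref{scales}, $\mu\xi^{\rm c}=\Om(L^*\lambda^2/\Xi^2)=\Om(\err)$. Hence $\xi^{\rm c}$ is a combination of the letters $\mu^{-1}\partial_j$ with $\Om(\err)$ coefficients, and $D\xi^{\rm c}=\Om(\err)$. By Lemma~\ref{calc}(iv), $\Phi^{\rm c}_{\tau*}$ preserves the classes $\Om$ on tensors of any fixed type. The formula $\partial_\tau\Phi^{\rm c}_{\tau*}S=-\Phi^{\rm c}_{\tau*}\mathcal L_{\xi^{\rm c}}S$ then gives
\begin{equation}\label{push}
 S=\Om(\kappa)\quad\Longrightarrow\quad\Phi^{\rm c}_{\tau*}S-S=\Om(\err\kappa).
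\end{equation}
Now $\mathcal L_ZA^{\rm c}$ is a sum of modes of size $L^*d_Z/\Xi$. Therefore
\begin{equation}\label{wc}
 W_Z^{\rm c}=\mathcal L_ZA^{\rm c}+\Om(\err d_Z/\Xi),\qquad w_Z^{\rm c}=\Om(L^*\varepsilon^\gamma d_Z).
\end{equation}
The operator $\mathcal N_Z$ costs a factor $L\Omega_Z=L\Xi d_Z$. Thus \eqref{force} and \eqref{lin} yield
\begin{equation}\label{Mc}
 \mathcal M^{\rm c}-\mathcal M\equiv\ddiv\bigl(T-T_{XX}+\Om(\err d_X^2)\bigr).
\end{equation}
Next consider \eqref{inv}. Since $\omega_Z\le\Xi d_Z$, the function $Du_Z:\mathcal L_{Z'}A^{\rm c}$ is a sum of modes of size $L^*d_Zd_{Z'}$. Its average is estimated by (b). The remaining terms are estimated by \eqref{wc}. This gives
\begin{equation}\label{Ic}
 \av{u_Z^{\rm c}\cdot u_{Z'}^{\rm c}}-\av{u_Z\cdot u_{Z'}}=\Om(\err d_Zd_{Z'}).
\end{equation}

By \eqref{wc}, $\mu w^{\rm c}_Z=\Om(\err\Omega_Z)$. So the letters of the corrected pair with rates $\mathrm m$ are $\Om(1)$ combinations of the old ones. By Lemma~\ref{calc}(ii), every $\Om$ estimate above holds for the corrected pair too. From now on, $\Om$ and $\Op$ refer to that pair. We have
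\begin{equation}\label{tilde}
 Du_Z^{\rm c}=\Om(L\Omega_Z),\qquad \tilde F_I=\Om(1/\Xi),\qquad Z^{\rm c}\tilde F_I=\Om(d_Z),\qquad
 \nabla\tilde\phi_I,\nabla\tilde\nu_I=\Om(1),
\end{equation}
and $|\nabla\tilde\phi_I|\ge1/4$ on $\supp\tilde F_I$.

\subsection{Principal fields}
Fix $I$ and work on $\supp f_I$. In this subsection we drop $I$, the tildes, and the superscript on $Z^{\rm c}$. The displacement field is
\[
 \xi=\nabla f\times\nabla\nu=\sqrt2F\cos(\Lambda\phi)\,\zeta+\sqrt2\Lambda^{-1}\sin(\Lambda\phi)\,\nabla F\times\nabla\nu .
\]
Its flow preserves $\nu$ and $\supp f$. Moreover $\mathcal L_Z[\nabla\nu]=0$, because $Z\nu$ is constant. Hence
\[
 W_Z^{\rm p}=g_Z[\nabla\nu],\qquad w_Z^{\rm p}=\nabla g_Z\times\nabla\nu,\qquad
 g_Z=\int_0^1(Zf)\circ\Phi^{\rm p}_{-\tau}\,d\tau .
\]

The gradient of $\xi$ is large, so we estimate $g_Z$ in an anisotropic class. Let $\mathscr A$ consist of the letters with rates $\mathrm p$ and the additional letter $\mu^{-1}\zeta\cn$. By Lemma~\ref{calc}(ii), $\Om$ estimates imply $O_{\mathscr A}$ estimates. Since $\zeta\cn\phi=Z\phi=0$, we have $e^{i\Lambda\phi}=O_{\mathscr A}(1)$. The alphabet is closed, by $[Z,\zeta]=0$ and \eqref{tilde}. Finally, $\xi$ is a combination of letters with coefficients $O_{\mathscr A}(\mu/\Xi)=O_{\mathscr A}(L^*\varepsilon^\gamma)$.

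We have $Zf=\sqrt2\Lambda^{-1}(ZF)\sin(\Lambda\phi)=O_{\mathscr A}(d_Z/\Lambda)$. Taylor's formula and Lemma~\ref{calc}(iv) give
\[
 g_Z-Zf+\tfrac12\xi\cn Zf=\int_0^1\tfrac12(1-\tau)^2\bigl((\xi\cn)^2Zf\bigr)\circ\Phi^{\rm p}_{-\tau}\,d\tau
 =O_{\mathscr A}(\err d_Z/\Lambda).
\]
Using $(\nabla F\times\nabla\nu)\cn\phi=-\zeta\cn F$, we compute
\[
 \xi\cn Zf=-\Lambda^{-1}\Gamma_Z\sin(2\Lambda\phi)+2\Lambda^{-2}\sin^2(\Lambda\phi)\,(\nabla F\times\nabla\nu)\cn ZF,
\]
where $\Gamma_Z=(ZF)\,\zeta\cn F-F\,\zeta\cn ZF=\Om(L^*\varepsilon^\gamma d_Z)$. The last term is $O_{\mathscr A}(\err d_Z/\Lambda)$, because $\mu/\Lambda=L^*\varepsilon$. Discarding the additional letter, we arrive at
\begin{align}
 g_Z&=\Lambda^{-1}\bigl(\sqrt2\,ZF\sin(\Lambda\phi)+\tfrac12\Gamma_Z\sin(2\Lambda\phi)\bigr)+\Op(\err d_Z/\Lambda),\label{g}\\
 w_Z^{\rm p}&=\bigl(\sqrt2\,ZF\cos(\Lambda\phi)+\Gamma_Z\cos(2\Lambda\phi)\bigr)\zeta+\Op(\err d_Z).\label{wp}
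\end{align}
In particular $W_Z^{\rm p}=\Op(d_Z/\Lambda)$ and $w_Z^{\rm p}=\Op(d_Z)$.

\subsection{Principal stresses and invariants}
The product $\Gamma_Z\Gamma_{Z'}$ is $\Om(\err d_Zd_{Z'})$. The supports are disjoint, so \eqref{wp} gives
\[
 w_Z^{\rm p}\otimes w_{Z'}^{\rm p}=\Phi^{\rm c}_{1*}T_{ZZ'}
 +\sum_I\sum_{j=1}^3c_{I,j}\cos(j\Lambda\tilde\phi_I)\,\tilde\zeta_I\otimes\tilde\zeta_I+\Op(\err d_Zd_{Z'}),
\]
with coefficients $c_{I,j}=\Om(d_Zd_{Z'})$. By \eqref{push}, we may replace $\Phi^{\rm c}_{1*}T_{ZZ'}$ by $T_{ZZ'}$. Since $\tilde\zeta_I\cn\tilde\phi_I=0$, both parts of Lemma~\ref{osc} apply to the double sum, with rates $\mathrm m$ and $\rho=\Lambda$. Each gains the factor $\mu/\Lambda=L^*\varepsilon$. Therefore
\begin{equation}\label{quad}
 \ddiv(w_X^{\rm p}\otimes w_X^{\rm p})=\ddiv\bigl(T_{XX}+\Op(\err d_X^2)\bigr),\qquad
 \av{w_Z^{\rm p}\cdot w_{Z'}^{\rm p}}=\av{\tr T_{ZZ'}}+\Op(\err d_Zd_{Z'}).
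\end{equation}
By \eqref{scales}, the other terms of \eqref{force} satisfy
\[
 w_Y^{\rm p}\otimes w_Y^{\rm p}=\Op(\varepsilon d_X^2),\qquad
 \mathcal N_{Z^{\rm c}}W_Z^{\rm p}=\Op(L\Xi d_Z^2/\Lambda)=\Op(L^*\varepsilon^{1-\gamma}d_X^2).
\]
Add \eqref{Mc} and use $\ddiv T\equiv-\ddiv R$. We obtain
\begin{equation}\label{S}
 \mathcal M^+-\mathcal M\equiv\ddiv(S-R),\qquad S=\Op\bigl(L^*(\varepsilon^{2\gamma}+\varepsilon^{1-\gamma})d_X^2\bigr),
\end{equation}
where $S$ need not be symmetric.

For the linear terms of \eqref{inv}, insert \eqref{g} and apply Lemma~\ref{osc}(i) to its two oscillating terms. Since $\Xi\le\Lambda$, this gives $\av{Du_Z^{\rm c}:W_{Z'}^{\rm p}}=\Op(\err d_Zd_{Z'})$. We combine this with \eqref{Ic}, \eqref{quad}, Lemma~\ref{theta} and $T_{YY}=\Om(\varepsilon d_X^2)$. In the general case the result is
\begin{equation}\label{EH}
 \mathcal E^+-\mathcal E-P=\Op(\err d_X^2),\qquad \mathcal H^+-\mathcal H-Q=\Op(\err d_Xd_Y).
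\end{equation}

\section{Closing the Iteration}\label{s:close}

It remains to symmetrize $S$. The next lemma, proved in Appendix~\ref{a:sym}, is the only step in which a nonlocal operator acts on the stress.

\begin{lemma}\label{sym}
Let a pair satisfy $Du_Z=O_{\mathrm r}(r_Z)$, and let $1\le\log r_0\le L$. For every matrix field $S=O_{\mathrm r}(\kappa)$ there is a symmetric $S'=O_{L\mathrm r}(L^5\kappa)$ with $\ddiv S'\equiv\ddiv S$. The map $S\mapsto S'$ is a spatial convolution with a distribution supported in $\{|x_3|\le1/L\}$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{step}]
We have
\[
 \frac{Z^+}{\Lambda d_Z}=\frac{L\Xi}{\Lambda}\,\frac{Z^{\rm c}}{L\Omega_Z}+\frac{w_Z^{\rm p}}{d_Z}\cdot\frac\nabla\Lambda ,
\]
and both coefficients are $\Op(1)$. By Lemma~\ref{calc}(ii), every $\Op$ estimate is an $O_{\mathrm f}$ estimate for the new pair. In particular
\[
 u_Z^+-u_Z=O_{\mathrm f}(d_Z),\qquad Du_Z^+=O_{\mathrm f}(\Lambda d_Z)=O_{\mathrm f}(L^{-2}\omega_{Z,+}).
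\]
Let $R^+$ be the symmetrization of $S$ given by Lemma~\ref{sym}, for the new pair and the rates $\mathrm f$. Then \eqref{C1} follows from \eqref{S}.

The new slow rates are $L^2\mathrm f$. Hence an estimate $O_{L\mathrm f}(\kappa)$ bounds a new slow word of length $n$ by $C^{n+1}L^{-n}n!^2\kappa$. Once $L\ge C$, it therefore implies the estimate $\preceq_+C\kappa$. This proves \eqref{C2}, since the increments are divergences, and it proves the first part of \eqref{C3}. Next,
\[
 d_{X,+}^2=\varepsilon^{2b\beta}d_X^2,\qquad d_{X,+}d_{Y,+}=\varepsilon^{b(\beta+\gamma)}d_Xd_Y .
\]
By \eqref{b}, we have $2b\beta<\min\{2\gamma,1-\gamma\}$ and $b(\beta+\gamma)<\min\{2\gamma,1\}$. So for small $\sigma$ and large $\lambda$, the bounds \eqref{S} and \eqref{EH} give the second part of \eqref{C3} and \eqref{C4}.

In the steady case, $A^{\rm c}$ and $A^{\rm p}$ are independent of $t$. Hence $W_Y^{\rm c}=W_Y^{\rm p}=0$ and $v^+=0$. Both flows are the identity outside the slab $\{|x_3|\le\ell+1/L\}$, which contains the supports of the increments and of $S$. Lemma~\ref{sym} widens the slab by $1/L$.
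\end{proof}

\section{Initialization and Passage to the Limit}\label{s:limit}

Let $\lambda_q=\lambda_0^{b^q}$. A subscript $q$ refers to the frequency $\lambda_q$, so that $d_{Z,q}=\lambda_{q+1}^{-\beta_Z}$. We choose $\sigma$ small, and then $\lambda_0$ large.

\subsection{An explicit initial iterate}
Assume the hypotheses of Theorem~\ref{main}. Take $X=V$ if $\gamma_v\le\gamma_B$, and $X=B$ otherwise. By \eqref{range}, we can choose $\beta<\gamma<1-2\beta$ so that the exponents $\beta_V,\beta_B$ attached to $V,B$ satisfy $\beta_V>\gamma_v$ and $\beta_B>\gamma_B$.

Let $e_q,h_q$ be smooth Fourier truncations of $e,h$ to frequencies at most $L_q$. For every $j$, they differ from $e,h$ by at most $C_jL_q^{-j}$. Choose $m$ with $\sup|h|<m<\frac12\inf e$. Then $m+h^2/m\le2m<\inf e$. Choose an integer $k$ between $\omega_{Y,0}/(2L_0)$ and $\omega_{Y,0}/L_0$. We use a variant of the shear flow in \cite{GS2}:
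\begin{gather*}
 \mathbf a=(\cos kx_3,\sin kx_3,0),\qquad \mathbf a^\perp=(-\sin kx_3,\cos kx_3,0),\qquad
 B_0=\sqrt m\,\mathbf a,\qquad v_0=\eta_1\mathbf a+\eta_2\mathbf a^\perp,\\
 \eta_1=h_0/\sqrt m,\qquad \eta_2=\bigl(e_0-d_{X,0}^2-m-h_0^2/m\bigr)^{1/2}.
\end{gather*}
On functions of $(t,x_3)$ we have $V_0=\partial_t$ and $B_0\cn=0$. So $(v_0,B_0)$ is a pair, and $\mathcal M_0=\pm\partial_tv_0=\ddiv R_0$, where
\[
 R_0=\pm(\mathbf r\otimes\be_3+\be_3\otimes\mathbf r),\qquad \mathbf r=k^{-1}(\eta_2'\mathbf a-\eta_1'\mathbf a^\perp).
\]
The gradients $Dv_0,DB_0$ have size $Ck$, and $R_0$ has size $C/k$. Each further derivative in $x_3$ costs $k$, and each in $t$ costs $CL_0$, with Gevrey constants. Since $1-\gamma>2b\beta$, the bounds \eqref{H1} hold for $M=2\max\{m^{1/2},m^{-1/2}\}$. Moreover,
\[
 \mathcal E_0=e_0-d_{X,0}^2,\qquad\mathcal H_0=h_0,\qquad \av{B_0}=0,\qquad \av{B_0\cdot\curl^{-1}B_0}=-m/k .
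\]

\subsection{Convergence and conserved quantities}
\begin{proof}[Proof of Theorem~\ref{main}]
We propagate \eqref{H1}, the equation $\mathcal M_q\equiv\ddiv R_q$, and the bounds
\[
 \mathcal E_q-e_q+d_{X,q}^2\preceq d_{X,q}^2/(2L_q),\qquad \mathcal H_q-h_q\preceq d_{X,q}d_{Y,q}/(2L_q).
\]
Given these at stage $q$, set
\[
 P=e_{q+1}-d_{X,q+1}^2-\mathcal E_q,\qquad Q=h_{q+1}-\mathcal H_q .
\]
The functions $e_{q+1}-e_q$ and $h_{q+1}-h_q$ decay faster than any power of $\lambda_q$. Their frequencies are at most $L_{q+1}\le\omega_{Y,q}$. Also $d_{X,q+1}^2\le d_{X,q}^2/(4L_q)$. By Bernstein's inequality, \eqref{H2} holds. Proposition~\ref{step} now gives the same statements at stage $q+1$. The bounds on $|B_q|$ persist, because $\sum_qd_{X,q}$ is small.

Let $w_q=u_{Z,q}-u_{Z,q-1}$ for $q\ge1$. By \eqref{C2}, the $v_q$ are uniformly bounded. Using $\partial_t=V_q-v_q\cn$, we get
\begin{equation}\label{incr}
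 |w_q|\le C\lambda_q^{-\beta_Z},\qquad|D_{x,t}w_q|\le C\lambda_q^{1-\beta_Z},\qquad
 |B_q\cn w_q|\le C\lambda_q^{1-\beta_B-\beta_Z}.
\end{equation}
By interpolation, $v_q\to v$ in $C^{\gamma_v}(\T^3\times\R)$ and $B_q\to B$ in $C^{\gamma_B}(\T^3\times\R)$. Since $R_q\to0$ uniformly, the limit solves \eqref{mhd} with $p=-\Delta^{-1}\ddiv\ddiv(v\otimes v-B\otimes B)$. It satisfies $\mathcal E=e$, $\mathcal H=h$, $|B|\ge1/M$ and $\av B=0$.

Along the flow of a divergence-free field $\xi$, the pushforward $B_\tau$ of a magnetic field satisfies $\partial_\tau B_\tau=\curl(\xi\times B_\tau)$. Hence
\[
 \partial_\tau\av{B_\tau\cdot\curl^{-1}B_\tau}=2\av{B_\tau\cdot(\xi\times B_\tau)}=0 .
\]
So each $B_q$ has magnetic helicity $-m/k$ at all times, and so does the uniform limit $B$.

For the last assertion we argue as in \cite{GS2}. Since $|B-B_q|\le C\lambda_q^{-\beta_B}$, the last bound in \eqref{incr} also holds for $B\cn w_q$. Let $\alpha\le1$, and consider two points of an integral curve of $B(t,\cdot)$ whose parameters differ by $s$. The values of $w_q$ at these points differ by at most
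\[
 C\lambda_q^{-\beta_Z}\min\{1,\lambda_q^{1-\beta_B}|s|\}\le C\lambda_q^{\alpha(1-\beta_B)-\beta_Z}|s|^\alpha .
\]
This is summable when $\alpha<\beta_Z/(1-\beta_B)$, which covers the stated exponents.
\end{proof}

\subsection{Steady flows and smooth velocities}
\begin{proof}[Proof of Theorem~\ref{steady}]
Let $c$ be a $2\pi$-periodic Gevrey function with $c(x_3)=x_3$ for $|x_3|\le3$. Put
\[
 \bar B=\be_3+c(x_3)\be_1,\qquad f=\bar B\cn\bar B=c'(x_3)\be_1 .
\]
Let $\psi(x_3)\ge0$ be a nonzero Gevrey bump supported in $[-1,1]$. For $0<\epsilon\le1$ set
\[
 v_0=0,\qquad B_0=\bar B+\epsilon\psi\be_1,\qquad R_0=\epsilon\psi(\be_1\otimes\be_3+\be_3\otimes\be_1).
\]
With $X=B$, we have $\mathcal M_0=f+\ddiv R_0$. Choose $\beta<1/3$ above the desired exponent, and take $\beta_Y=1/3$. We have $1\le|B_0|\le C$. So \eqref{H1} holds with a fixed $M$, if we take first $\lambda_0$ large and then $\epsilon$ small.

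Iterate the steady case of Proposition~\ref{step}, starting from $\ell=1$. We may assume that $\sum_q2/L_q\le1/2$. As above, the $B_q$ converge in the desired H\"older space to a nowhere vanishing field $u$ with $\ddiv(u\otimes u)\equiv f$. The difference $w=u-\bar B$ is supported in $\{|x_3|\le3/2\}$, and $\av w=\epsilon\av\psi\be_1$ by \eqref{C2}. Since $f=\be_1$ on $\supp w$,
\[
 \av{f\cdot u}=\av{cc'}+\av{w\cdot\be_1}=\epsilon\av\psi>0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{smooth}]
We realize the force $f$ as the inertial force in a uniformly accelerated slab. Keep the notation of the preceding proof, with $u\in C^{\gamma_B}$. The Alfv\'en wave
\[
 v=\tfrac12\bigl(c(x_3+t)-c(x_3-t)\bigr)\be_1,\qquad
 B_*=\be_3+\tfrac12\bigl(c(x_3+t)+c(x_3-t)\bigr)\be_1
\]
is a smooth solution of \eqref{mhd}. For $|t|\le1$ and $|x_3|\le2$, it satisfies $v=t\be_1$ and $B_*=\bar B$. Define
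\[
 B(t,x)=B_*(t,x)+w(x-\tfrac12t^2\be_1),\qquad |t|\le1 .
\]
This field is nowhere zero. The added term is transported by $v$, which is constant in space near its support. Hence $(v,B)$ solves the induction equation. The tensor $B\otimes B-B_*\otimes B_*$ is a translate of $u\otimes u-\bar B\otimes\bar B$, whose divergence is a gradient. Hence the momentum equation holds too. Finally,
\[
 \mathcal H(t)=\av{v\cdot B_*}+t\epsilon\av\psi,
\]
and the first term is constant because $(v,B_*)$ is a smooth solution.
\end{proof}

\appendix
\section{Derivative Classes}\label{a:class}

\begin{proof}[Proof of Lemma~\ref{calc}]
Part (i) follows from Leibniz' rule and the inequalities $\binom njj!^2(n-j)!^2\le n!^2$ and $(n+1)!^2\le4^nn!^2$.

For (ii), expand $D_1\cdots D_nf$ into products of $n+1$ factors. Each factor is a word applied to $f$ or to a coefficient. If the lengths of these words are $j_0,\dots,j_n$, then $\sum j_l\le n$. Give the product the weight $\prod j_l!^2$. It is bounded by $C^{2n+1}\kappa$ times its weight. Applying one more operator multiplies the total weight by at most $C\sum_l(j_l+1)^2\le C(2n+1)^2$. So the total weight is at most $C^nn!^2$, which proves (ii).

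The same count proves (iii). There, a factor $\partial^\alpha\Psi(f)$ has weight $|\alpha|!^2$, and differentiating it creates a new factor $E_if$.

For (iv), put $E_0=\partial_\tau+\xi$. Each bracket $[E_0,E_i]$ is an $O(1)$ combination of letters. For a word $\mathsf E$ of length $n$, write
\[
 E_0\mathsf Ef=\mathsf E(c_0f)+[E_0,\mathsf E]f .
\]
Consider the terms in which $j$ letters fall on a coefficient and a word of length $n-j$ falls on $f$. The first summand has $\binom nj$ such terms. The second has at most $C\binom n{j+1}\le Cn\binom nj$.

Along a trajectory of $E_0$, let $m_n$ be the maximum of $|\mathsf Ef|/(C_1^ll!^2)$ over the words of length $l\le n$. Here $C_1$ is twice the largest constant in the hypotheses. Then
\[
 \frac{|E_0\mathsf Ef|}{C_1^nn!^2}\le C(n+1)\sum_{j\le n}2^{-j}m_n\le2C(n+1)m_n .
\]
Gr\"onwall's inequality gives $m_n\le Ce^{2C(n+1)}\kappa$ for $|\tau|\le1$, as required.
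\end{proof}

\section{Coordinates Adapted to a Pair}\label{a:chart}

\begin{proof}[Proof of Lemma~\ref{chart}]
\emph{1. The coordinates.} The flows of $V$ and $B$ commute, so the map sends $\partial_{y^0}$ to $V$ and $\partial_{y^3}$ to $B$. By \eqref{H1} and Gr\"onwall's inequality, the spatial differential of $\exp(y^0V+y^3B)$ is within $C|\hat y|$ of the identity. This flow preserves the field $B$. On the initial disc, $|B-B(z_0)|\le C|\hat y|$.

It follows that the differential of our map in $(y^1,y^2,y^3)$ is within $C(M)|\hat y|$ of the matrix with columns $\bff_1,\bff_2,B(z_0)$. For small $c_0$, the map is therefore injective on each convex time slice of the box. The image of a slice has small diameter, so it embeds in $\T^3$. This proves everything except the bound $\Os(1)$.

\emph{2. The bound $B=\Os(1)$.} We have $VB=(Dv)B$ and $B\cn B=(DB)B$. So for each slow letter $E_i$, the vector $\mathbf b=(B,1)$ satisfies $E_i\mathbf b=M_i\mathbf b$ with $M_i=\Os(1)$. Hence $E_{i_1}\cdots E_{i_n}\mathbf b=(D_1\cdots D_n\Id)\mathbf b$, where $D_lN=E_{i_l}N+NM_{i_l}$. Lemma~\ref{calc}(ii) gives $B=\Os(1)$.

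\emph{3. The gradients of the coordinates.} Introduce parameters $|\tau_0|\le1/\omega_V$ and $|\tau_3|\le1/\omega_B$. Add $\omega_V^{-1}\partial_{\tau_0}$ and $\omega_B^{-1}\partial_{\tau_3}$ to the slow letters. The enlarged alphabet is closed, and $U=\tau_0V+\tau_3B$ is an $O(1)$ combination of its letters. Let $\Pi_\tau(\tau_0,\tau_3,z)\in\R^3$ be the lifted spatial position of $\exp(-\tau U)z$, and let $\mathsf J_\tau=D_x\Pi_\tau$. Then
\[
 (\partial_\tau+U)\mathsf J_\tau=-\mathsf J_\tau(\tau_0Dv+\tau_3DB),\qquad\mathsf J_0=\Id .
\]
By Lemma~\ref{calc}(iv), $\mathsf J:=\mathsf J_1=O(1)$. Also $\partial_{\tau_3}\Pi_1=-\mathsf JB$.

On the chart we have $\Pi_1(y^0(z),y^3(z),z)=x_0+y^1\bff_1+y^2\bff_2$. Differentiating this identity in $x$ gives
\[
 \nabla y^3=\frac{\mathsf J^T\bff_3}{\bff_3\cdot\mathsf JB},\qquad
 \nabla y^a=\mathsf J^T\bff_a-(\bff_a\cdot\mathsf JB)\nabla y^3\quad(a=1,2).
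\]
The right-hand sides are evaluated on the graph $\tau_0=y^0(z)$, $\tau_3=y^3(z)$. There $\bff_3\cdot\mathsf JB\ge1/(2M)$. So they are restrictions to the graph of functions that are $O(1)$ at its points.

On such restrictions, $V$, $B$ and $\partial_j$ act as $V+\partial_{\tau_0}$, $B+\partial_{\tau_3}$ and $\partial_j+(\partial_jy^3)\partial_{\tau_3}$, with $\partial_jy^3$ given by the displayed formula. Since $\omega_B\le\lambda$, the slow letters act as $O(1)$ combinations of the enlarged alphabet. Lemma~\ref{calc}(ii) completes the proof.
\end{proof}

\section{Symmetric Stresses}\label{a:sym}

We use difference kernels, as in the commutator estimates of \cite{GS2}. Symmetric solutions of the divergence equation with controlled support were constructed by a different method in \cite{IO}.

\begin{proof}[Proof of Lemma~\ref{sym}]
\emph{1. A kernel estimate.} Let $\mathcal K$ be a smooth kernel on $\T^3$, supported within distance $\ell\le6$ of the origin, with
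\begin{equation}\label{ker}
 |\partial^\alpha\mathcal K|\le C^{|\alpha|+1}|\alpha|!^2\,\ell^{-3}(L/\ell)^{|\alpha|}.
\end{equation}
We claim that $f=O_{\mathrm r}(\kappa)$ implies $\mathcal K*f=O_{L\mathrm r}(\kappa)$.

For a letter $E$, let $\hat E$ be the vector field in $(t,x,x')$ that acts as $E$ in both $(t,x)$ and $(t,x')$. The letters are divergence free, so
\[
 E\int F(t,x,x')\,dx'=\int\hat EF\,dx' .
\]
The difference $\eta=x-x'$ satisfies $\hat\partial_j\eta=0$ and $\hat Z\eta=u_Z(x)-u_Z(x')$. Let $\mathsf E$ be a word of length $n$ with rates $\mathrm r$. Commuting $D$ through a letter produces an operator of the kind in Lemma~\ref{calc}(ii), acting on the gradient. Hence $|D(\mathsf Eu_Z)|\le C^{n+1}n!^2r_Z$, and therefore
\[
 |\hat{\mathsf E}\hat Z\eta|=|\mathsf Eu_Z(x)-\mathsf Eu_Z(x')|\le C^{n+1}n!^2r_Z|\eta| .
\]
So where $|\eta|\le\ell$, each lifted letter with rates $L\mathrm r$ maps $L\eta/\ell$ to an $O(1)$ function. By Lemma~\ref{calc}(i),(iii), the product $\mathcal K(\eta)f(t,x')$ is $O(\ell^{-3}\kappa)$ in the lifted alphabet. Integration in $x'$ proves the claim.

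\emph{2. The singular part.} Let $\chi$ be a radial Gevrey cutoff that equals $1$ near $0$ and is supported in the unit ball. Put $\mathsf G(x)=-\chi(Lx)/(4\pi|x|)$. Then $\Delta\mathsf G=\delta_0-L^3\psi_0(Lx)$, where $\psi_0$ is Gevrey and supported in the unit ball. Set
\[
 g=\mathsf G*\ddiv S,\qquad S_1=Dg+Dg^T,\qquad S_0=L^3\psi_0(L\,\cdot)*S .
\]
Since $\Delta g\equiv\ddiv S_1$, we have $\ddiv S\equiv\ddiv(S_1+S_0)$.

To estimate $S_1$, split $\mathsf G$ smoothly into dyadic pieces $\mathsf G_\ell$ with $\ell=2^{-j}/L$. Both $\ell^{-2}\mathsf G_\ell$ and $D^2\mathsf G_\ell$ satisfy \eqref{ker}. For $\ell\le1/r_0$, put both derivatives on $S$. These pieces contribute $\sum\ell^2r_0^2\kappa\le C\kappa$. For the at most $C\log r_0$ other pieces, put both derivatives on the kernel. Thus $S_1=O_{L\mathrm r}(L\kappa)$.

\emph{3. The smooth part.} Let $\bar S_0$ be the average of $S_0$ over $x_1,x_2$. Let $\pi^{jk}$ be the orthogonal projection onto the horizontal plane, and put $\partial_j^h=\pi^{jk}\partial_k$. Let $\Delta_h^{-1}$ be the inverse horizontal Laplacian on functions with zero horizontal mean. Define
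\[
 g_1=\Delta_h^{-1}\ddiv(S_0-\bar S_0),\qquad
 S_2^{jk}=\partial_k^hg_1^j+\partial_j^hg_1^k-\pi^{jk}\ddiv g_1 .
\]
Then $S_2$ is symmetric and $\ddiv S_2=\Delta_hg_1=\ddiv(S_0-\bar S_0)$. Let $S_3$ be the symmetric matrix that has the same third column as $\bar S_0$ and has zero upper left $2\times2$ block. Then $\ddiv S_3=\ddiv\bar S_0$.

The horizontal Green function is integrable. So $S\mapsto S_2+S_3$ is a convolution with $L^5$ times a kernel that satisfies \eqref{ker} with $\ell=6$. This kernel is supported in $\{|x_3|\le1/L\}$. The tensor $S'=S_1+S_2+S_3$ has all the required properties.
\end{proof}

\end{document}
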